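\documentclass[11pt,oneside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumerate}
\usepackage[scale=.8]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\title{The isodiametric problem for nonnegatively curved manifolds of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

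\begin{document}

\begin{abstract}
We prove that a closed $n$-dimensional Riemannian manifold with nonnegative sectional curvature and diameter $D$ has volume at most $Cn^{-1}(\log n)^{19}$ times the volume of a Euclidean ball of radius $D$. Flat tori show that this is optimal apart from the power of the logarithm. Thus, up to logarithmic factors, we determine the largest volume compatible with a given diameter, and extend the Coxeter--Few--Rogers bound for lattice coverings from flat tori to all closed manifolds of nonnegative curvature.

The proof finds a point far from a given one as the midpoint of the endpoints of two coupled Gaussian jumps along geodesics. Its geometric core is an estimate showing that, under a weak lower bound on volume, Toponogov's inequality along such a jump is almost an equality.
\end{abstract}

\maketitle

\section{Introduction}

The isodiametric problem asks for the largest volume of a closed Riemannian manifold with a given diameter and a given lower bound on the curvature. Its oldest instance is Alexandrov's conjecture~\cite{Ale55} that a convex surface of intrinsic diameter $D$ has area at most $\pi D^2/2$ (see~\cite{CC92} for a partial result and \cite[Sec.~1]{LS26} for the history, including a recent preprint of Tseng presenting a proof). For a closed connected $n$-manifold $M$ with nonnegative sectional curvature, Bishop's inequality gives
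\begin{equation}\label{eq:theta}
\theta(M):=\frac{\omega_n(\diam M)^n}{\vol M}\ge1,
\end{equation}
where $\omega_n$ is the volume of the unit ball in $\RR^n$. The problem is to find the infimum $\Theta_n$ of $\theta(M)$ over all such manifolds.

Grove and Petersen~\cite{GP92} solved the analogous problem with the radius $\min_x\max_y d(x,y)$ in place of the diameter. There Bishop's bound is optimal in every dimension. Their description of the almost extremal manifolds implies $\Theta_n>1$, but gives no rate. Recently Lai and Sun~\cite{LS26} asked, in the setting of nonnegative Ricci curvature, how far~\eqref{eq:theta} can be improved. They obtained $\theta(M)>2$ for nonnegatively curved two-spheres and for Ricci-flat K3 surfaces. In high dimensions much more is known when $M$ is a flat torus, because $\theta(M)$ is then the density of a lattice covering of $\RR^n$ by balls. Coxeter, Few and Rogers~\cite{CFR59} proved that this density is at least $cn$, and Rogers~\cite{Rog59} constructed lattices for which it is at most $n$ times a power of $\log n$. We are not aware of any result in the literature which excludes that curved manifolds are far more efficient than tori, as they are for the radius.

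This paper makes two contributions. \textbf{(I)}~We prove that $\Theta_n\ge cn(\log n)^{-19}$ (Theorem~\ref{thm:main} below). Hence $\Theta_n=n^{1+o(1)}$, and flat tori solve the isodiametric problem in nonnegative sectional curvature up to a power of $\log n$. \textbf{(II)}~We prove a flatness estimate with explicit dependence on the dimension (Proposition~\ref{prop:flat}). If all balls of radius $\sqrt n$ have at least a fraction $n^{-1}\lceil\log n\rceil^{19}$ of the Euclidean volume, then the Euclidean law of cosines holds, up to a bounded error, for a random geodesic segment of length of order $\sqrt{\log n}$ and a third point at distance almost $\sqrt n$. The exceptional third points have weight smaller than every power of $n^{-1}$.

The argument in~\cite{CFR59} uses the Delaunay decomposition, which on a torus is determined by the distance function from one point. No argument based on a single point can work in the curved case, since it would apply to the radius as well (see Section~\ref{sec:radius}). Our proof is guided by the following picture. If $\theta(M)$ is much smaller than $n$, then the paths of length about $\diam M$ between two typical points $x$ and $y$ reach $y$ from far fewer than $n$ directions. In a flat manifold one could move $y$ orthogonally to these directions until its distance from $x$ exceeds the diameter. The difficulty is that the points reached in this way are very atypical, while volume only gives good control of the curvature near typical points. We therefore represent the atypical point as a midpoint of two points $y_+$ and $y_-$, each obtained from $y$ by a Gaussian jump along a geodesic. The two jumps are coupled so that they are opposite in the few dangerous directions and equal in all others. Each of $y_\pm$ is typical, so the flatness estimate applies to it, and Toponogov's theorem transfers the resulting bounds to the midpoint.

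Several ingredients come from earlier work. Coupled geodesic steps with uniformly distributed marginals were brought to the isodiametric problem in~\cite{LS26}. The coupling there reverses all components of the step, and on flat tori it returns~\eqref{eq:theta}. Coupling by predictable reflections is classical, see e.g.~\cite{Ken86}. As in~\cite{MM21}, a jump is recorded by its initial velocity, since its endpoints need not determine the geodesic. The random walk that stays orthogonal to the nearly active constraints is borrowed from discrepancy theory~\cite{Ban10,LM15}, and Lemma~\ref{lemma:cluster} is a weighted relative of Sudakov's minoration~\cite[Ch.~3]{LT91}.

The paper is organized as follows. Section~\ref{sec:results} states the main theorem and the three results from which it is deduced. Section~\ref{sec:examples} discusses flat tori and flattened projective spaces. All proofs are in Section~\ref{sec:proofs}. The standard facts from comparison geometry and the Gaussian estimates that we use are stated in Appendix~\ref{app}.

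\section{The isodiametric inequality and Gaussian jumps along geodesics}\label{sec:results}

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $n\ge2$ with nonnegative sectional curvature, distance $d$ and volume $V$. Integrals over $M$ are taken with respect to the Riemannian volume, and those over tangent spaces with respect to Lebesgue measure. A vector $b\in T_pM$ is \emph{minimal} if $d(p,\Exp_pb)=|b|$. We fix a Borel map $(p,z)\mapsto\Log_pz$ selecting a minimal vector with $\Exp_p\Log_pz=z$.

On any $n$-dimensional Euclidean space, $\gamma_s$ is the centred Gaussian measure with covariance $sI$ and $g_s(v)=(2\pi s)^{-n/2}e^{-|v|^2/2s}$ is its density. For $r\ge0$ we write $g_s(r)$ for the value of $g_s$ at vectors of length $r$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

\subsection{The isodiametric constant}

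\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every closed connected Riemannian manifold $M$ of dimension $n\ge2$ with nonnegative sectional curvature satisfies
\[
\vol M\le C\,\frac{(\log n)^{19}}{n}\,\omega_n(\diam M)^n .
\]
\end{thm}

\begin{cor}\label{cor:order}
For every $n\ge2$ we have $cn(\log n)^{-19}\le\Theta_n\le Cn(\log n)^{2.05}$. In particular, the infimum of the diameters of closed connected nonnegatively curved $n$-manifolds of volume $\omega_n$ equals
\[
1+\frac{\log n+O(\log\log n)}{n}\qquad\text{as }n\to\infty .
\]
\end{cor}

\begin{remark}
\begin{enumerate}[(i)]
\item We have not optimized the exponent $19$, and we do not determine the correct power of the logarithm.
\item The proof uses Toponogov's theorem repeatedly. It does not decide whether Theorem~\ref{thm:main} holds under nonnegative Ricci curvature.
\end{enumerate}
\end{remark}

By~\eqref{eq:theta}, Theorem~\ref{thm:main} needs to be proved only for large $n$. In the rest of this section and in Section~\ref{sec:proofs} we therefore assume that $n$ exceeds a sufficiently large absolute constant. We put
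\begin{equation}\label{eq:param}
L=\lceil\log n\rceil,\quad \tau=L^{-3},\quad \sigma=\frac{\tau(1-\tau)}{L},\quad s_0=(1-\tau)^2+\sigma,\quad m_0=8L,\quad m_1=2^9L^2 .
\end{equation}
Note that $1-2\tau\le s_0\le1-\tau$. In any $n$-dimensional Euclidean space, $\Sigma$ denotes the shell
\[
\Sigma=\{u:\ 1-\tau\le|u|^2\le1+\tau\}.
\]

\subsection{Gaussian jumps and their defect}

\begin{defn}
A \emph{Gaussian jump of variance $s$} is a random element $(y,w)$ of $TM$ such that $y$ is uniformly distributed on $M$ and, given $y$, the vector $w$ has law $\gamma_s$. The \emph{defect} of two vectors $b,w\in T_yM$ is
\[
\Delta_y(b,w)=\tfrac12|b-w|^2-\tfrac12\,d(\Exp_yb,\Exp_yw)^2 .
\]
\end{defn}

By Liouville's theorem, the law of a Gaussian jump is invariant under the geodesic flow. In particular, $\Exp_yw$ is uniformly distributed. By Toponogov's theorem, the defect is nonnegative if $b$ or $w$ is minimal.

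For $y,z\in M$ put $u_y(z)=(\Log_yz)/((1-\tau)\sqrt n)$. The \emph{exceptional set} of $(y,w)\in TM$ is
\[
B(y,w)=\{z\in M:\ u_y(z)\notin\Sigma\ \text{ or }\ \Delta_y(\Log_yz,w)>1\}.
\]

\begin{defn}\label{def:regular}
We call $(y,w)\in TM$ \emph{regular} if
\begin{enumerate}[(R1)]
\item $\bigl||w|^2-m_0\bigr|\le1$,
\item $|\Log_y(\Exp_yw)-w|\le1$,
\item $\int_{B(y,w)}g_{s_0}\bigl(d(z,\Exp_yw)\bigr)\dd z\le e^{-L^3}$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:flat}
Suppose that every closed ball of radius $\sqrt n$ in $M$ has volume at least $n^{-1}L^{19}\omega_nn^{n/2}$. Then a Gaussian jump of variance $m_0/n$ is regular with probability at least $1-C/L$.
\end{prop}

\subsection{A partition function of broken geodesics}

Instead of counting geodesics from $x$ to $y$, we integrate over the paths which first jump from $x$ with velocity $a$ and then follow a shortest geodesic to $y$. For $x,y\in M$, $a\in T_xM$ and a Borel set $B\subseteq M$, define
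\begin{align}
F(x,a,y)&=(2\pi\sigma)^{-n/2}\exp\left\{\frac L2\left(n-\frac{|a|^2}{\tau}-\frac{d(\Exp_xa,y)^2}{1-\tau}\right)\right\},\label{eq:F}\\
U_B(x,y)&=\int_{T_xM}F(x,a,y)\,\ind_B(\Exp_xa)\dd a,\qquad U=U_M.\nonumber
\end{align}
The vector $a$ need not be minimal. The normalization is chosen so that in $\RR^n$ the same formula gives $U(x,y)=e^{L(n-|x-y|^2)/2}$.

\begin{lemma}\label{lemma:partition}
Suppose that $\diam M=\sqrt n$ and write $\theta=\theta(M)$.
\begin{enumerate}[(a)]
\item For all $x,y_+,y_-\in M$ with $d(y_+,y_-)\le2$ we have
\[
\int_{T_xM}\sqrt{F(x,a,y_+)F(x,a,y_-)}\dd a\ge e^{-L}.
\]
\item For all $y\in M$ and $\lambda>0$ we have $\vol\{x:U(x,y)^{1/L}>\lambda\}\le3\theta V/\lambda$.
\item If $y\in M$ and $\int_Bg_{s_0}(d(z,y))\dd z\le e^{-L^3}$, then $\vol\{x:U_B(x,y)>e^{-L^3/2}\}\le2\theta V/n$.
\end{enumerate}
\end{lemma}

\subsection{Coupling of Gaussian vectors}

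The last ingredient is purely Euclidean. For a finite Borel measure $\mu$ on $\Sigma\subset\RR^n$ and $m\ge0$, put
\begin{equation}\label{eq:Z}
Z_m(\xi)=e^{-Lm/2}\int e^{L\langle u,\xi\rangle}\mu(\mathrm du),\qquad
N_m=\int\min\bigl\{Z_m(\xi)^{1/L},\,e^{m_1/2}\bigr\}\,\gamma_m(\mathrm d\xi).
\end{equation}
We will see that, for $m\ge m_1$, the numbers $N_m$ control how many separated directions contribute to $Z$. When they are small compared with $n$, the function $Z_{m_0}$ is small at the average of two nearby Gaussian vectors.

\begin{prop}\label{prop:coupling}
Suppose that
\begin{equation}\label{eq:couplinghyp}
\mu(\Sigma)\le e^{L^2}\qquad\text{and}\qquad\sum_{j=0}^{8L^2-1}N_{m_1+j/L}\le nL^{-4}.
\end{equation}
Then there are random vectors $\xi^+$ and $\xi^-$ on a common probability space, each with law $\gamma_{m_0}$, such that with probability at least $1-C/L$,
\begin{equation}\label{eq:couplingconcl}
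|\xi^+-\xi^-|\le\sqrt n\qquad\text{and}\qquad Z_{m_0}\Bigl(\frac{\xi^++\xi^-}{2}\Bigr)\le e^{-10L}.
\end{equation}
\end{prop}

\section{Examples}\label{sec:examples}

The first example shows that the power of $n$ in Theorem~\ref{thm:main} is correct. The second shows that the diameter cannot be replaced by the radius.

\subsection{Flat tori}\label{sec:tori}

Let $\Gamma\subset\RR^n$ be a lattice. The diameter of $\RR^n/\Gamma$ is the least $r$ for which the closed balls of radius $r$ centred at the points of $\Gamma$ cover $\RR^n$. Hence $\theta(\RR^n/\Gamma)=\omega_nr^n/\det\Gamma$ is the density of this covering. Rogers~\cite{Rog59} proved that in every dimension $n\ge2$ there is a lattice covering by balls of density at most
\[
Cn(\log n)^{\frac12\log_2(2\pi e)},\qquad\text{where }\tfrac12\log_2(2\pi e)<2.05 .
\]
The power of the logarithm has since been lowered, see e.g.~\cite{GLPS25}, and every such improvement carries over to the upper bound in Corollary~\ref{cor:order}. In the other direction, \cite{CFR59} gives $\theta(\RR^n/\Gamma)\ge(e^{-3/2}+o(1))n$. We do not use that result.

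\subsection{Flattened projective spaces}\label{sec:radius}

For $\varepsilon>0$, let $M_\varepsilon$ be the quotient of the ellipsoid
\[
\{(v,t)\in\RR^n\times\RR:\ |v|^2+\varepsilon^{-2}t^2=1\}
\]
by the antipodal map. It has positive curvature. Its volume is at least $\omega_n$, because the upper half of the ellipsoid projects onto the unit ball. Following the meridians shows that every point is within distance $1+\varepsilon$ of the image of the pole. Thus no improvement of Bishop's bound holds in terms of the radius. These manifolds approximate one of the extremal spaces in~\cite{GP92}. Their diameter is at least $\sqrt2$, as two orthogonal points of the equator show.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:flat}}

Put $\theta_0=nL^{-19}$ and $\Lambda=L^7$. Let $(y,w)$ be a Gaussian jump of variance $m_0/n$ and let $\hat w=\Lambda w$. We first estimate the defect along the longer jump $\hat w$ and then scale down.

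\smallskip
\emph{Step 1: the defect is small on a set of measure at least $1/n$.}
By Lemma~\ref{lemma:mass}, the function
\[
\mathcal A(s)=\frac1V\int_M\int_Mg_s(d(p,z))\dd z\dd p
\]
is nonincreasing and takes values in $[0,1]$. Put $T_0=16L^{15}/n$. The interval with endpoints $(1+\tau/8)^2s_0$ and $(1+\tau/4)^2s_0$ has length at least $\tau/8$, so it contains at least $\tau/(8T_0)$ terms of an arithmetic progression with difference $T_0$. Hence we can fix $\kappa\in[\tau/8,\tau/4]$ such that $s=(1+\kappa)^2s_0$ satisfies
\begin{equation}\label{eq:pigeon}
\mathcal A(s)-\mathcal A(s+T_0)\le\frac{8T_0}{\tau}=\frac{128L^{18}}{n}.
\end{equation}
We have $1/2\le s\le1-\tau/3$. By the hypothesis and the Bishop--Gromov inequality, every ball of radius $r\le\sqrt n$ has volume at least $\omega_nr^n/\theta_0$. So Lemma~\ref{lemma:mass} and~\eqref{eq:chi} give
\begin{equation}\label{eq:masslower}
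\int_Mg_s(d(z,q))\dd z\ge\frac{1}{\theta_0}\,\PP(s\chi^2_{n+2}\le n)\ge\frac1{2\theta_0}\qquad\text{for every }q\in M .
\end{equation}

Consider the geodesic $\eta(t)=\Exp_y(t\hat w)$ and put $p=\eta(1)$, $q=\eta(-\kappa)$ and $W=-(1+\kappa)\dot\eta(1)$. By Liouville's theorem, $(p,W)$ is a Gaussian jump of variance $T=(1+\kappa)^2\Lambda^2m_0/n\le T_0$, and $q=\Exp_pW$ is uniformly distributed. For $z\in M$ let $\delta(z)=\Delta_p(\Log_pz,W)\ge0$, so that
\[
g_s(\Log_pz-W)=g_s(d(z,q))\,e^{-\delta(z)/s}.
\]
Given $p$, the expectation of the left-hand side is $g_{s+T}(d(p,z))$. Therefore
\[
\E\int_Mg_s(d(z,q))\bigl(1-e^{-\delta(z)/s}\bigr)\dd z=\mathcal A(s)-\mathcal A(s+T)\le\frac{128L^{18}}{n},
\]
by~\eqref{eq:pigeon}. Let $\mathcal E\subseteq TM$ be the set of $(y,w)$ for which
\begin{equation}\label{eq:E}
\int_{\{\delta>1\}}g_s(d(z,q))\dd z\le\frac1{4\theta_0}.
\end{equation}
Since $1-e^{-\delta/s}\ge1/2$ when $\delta>1$, Markov's inequality gives
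\[
\PP((y,w)\notin\mathcal E)\le C\theta_0L^{18}/n=C/L .
\]

Fix $(y,w)\in\mathcal E$ and let $\mathcal G$ be the set of minimal $b'\in T_yM$ with $\Delta_y(b',\hat w)\le1/\kappa$. Suppose that $\delta(z)\le1$. By Lemma~\ref{lemma:defect}(b), we then have $\Log_yz\in\mathcal G$ and $\Delta_y(\Log_yz,-\kappa\hat w)\le1$. The latter inequality and $s\ge1/2$ imply $g_s(\Log_yz+\kappa\hat w)\ge e^{-2}g_s(d(z,q))$. Now Bishop's inequality~\eqref{eq:bishop}, \eqref{eq:masslower} and~\eqref{eq:E} yield
\begin{equation}\label{eq:G}
\gamma_s(\mathcal G+\kappa\hat w)\ge\int_{\{\delta\le1\}}g_s(\Log_yz+\kappa\hat w)\dd z\ge\frac{e^{-2}}{4\theta_0}\ge\frac1n .
\end{equation}

\smallskip
\emph{Step 2: the defect is moderate off a very small set.}
Let $b\in T_yM$ be arbitrary and let $b'\in\mathcal G$. Since $b'$ is minimal, \eqref{eq:hinge} and the triangle inequality give $d(\Exp_yb',p)\le|b'-b|+d(\Exp_yb,p)$. By the Cauchy--Schwarz inequality,
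\[
\frac{|b'-\hat w|^2-2\Delta_y(b',\hat w)}{1+\kappa}=\frac{d(\Exp_yb',p)^2}{1+\kappa}\le\frac{|b'-b|^2}{\kappa}+d(\Exp_yb,p)^2 .
\]
We combine this with the Euclidean identity
\[
\frac{|b'-b|^2}{\kappa}+|b-\hat w|^2-\frac{|b'-\hat w|^2}{1+\kappa}=\frac{|(1+\kappa)b-b'-\kappa\hat w|^2}{\kappa(1+\kappa)}
\]
and minimize over $b'\in\mathcal G$ to obtain
\[
\Delta_y(b,\hat w)\le\frac1\kappa+\frac1{2\kappa}\dist\bigl((1+\kappa)b,\ \mathcal G+\kappa\hat w\bigr)^2 .
\]
If the distance on the right is at most $4L^{3/2}$, then $\Delta_y(b,\hat w)\le(1+8L^3)/\kappa\le72L^6$. Moreover, $(1+\kappa)b$ has law $\gamma_s$ when $b$ has law $\gamma_{s_0}$. Hence~\eqref{eq:G} and the concentration inequality~\eqref{eq:conc} show that
\begin{equation}\label{eq:step2}
\gamma_{s_0}\{b\in T_yM:\ \Delta_y(b,\hat w)>72L^6\}\le ne^{-4L^3}\qquad\text{for }(y,w)\in\mathcal E .
\end{equation}

\smallskip
\emph{Step 3: conditions \textup{(R1)} and \textup{(R3)}.}
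By~\eqref{eq:chi}, condition (R1) fails with probability at most $2e^{-n/(8m_0^2)}\le1/L$. Suppose that $(y,w)\in\mathcal E$ satisfies (R1). If $b$ is minimal and $\Delta_y(b,\hat w)\le72L^6$, then Lemma~\ref{lemma:defect}(a) gives $\Delta_y(b,w)\le72L^6/\Lambda\le1$. Furthermore, $1\le s_0/(1-\tau)^2\le1+\tau/4$, so by~\eqref{eq:chi} the set of $b$ with $b/((1-\tau)\sqrt n)\notin\Sigma$ has $\gamma_{s_0}$-measure at most $2e^{-n\tau^2/32}$. Using~\eqref{eq:step2} and~\eqref{eq:bishop} we get
\begin{equation}\label{eq:weighty}
\int_{B(y,w)}g_{s_0}(d(z,y))\dd z\le ne^{-4L^3}+2e^{-n\tau^2/32}\le e^{-3L^3}.
\end{equation}
It remains to move the centre of the weight to $y'=\Exp_yw$. Reversing the geodesic, we write $y=\Exp_{y'}w'$ with $|w'|=|w|$. Then $d(z,y)\le|\Log_{y'}z-w'|$ by~\eqref{eq:hinge}, and so~\eqref{eq:bishop} gives
\[
\int_M\frac{g_{s_0}(d(z,y'))^2}{g_{s_0}(d(z,y))}\dd z\le\int_{T_{y'}M}\frac{g_{s_0}(v)^2}{g_{s_0}(v-w')}\dd v=e^{|w|^2/s_0}\le e^{L^3}.
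\]
Together with~\eqref{eq:weighty} and the Cauchy--Schwarz inequality, this proves (R3).

\smallskip
\emph{Step 4: condition \textup{(R2)}.}
Let $(y,w)\in\mathcal E$. By~\eqref{eq:step2} there is a vector $b$ such that $\Delta_y(b,\hat w)$ and $\Delta_y(-b,\hat w)$ are both at most $72L^6$. By~\eqref{eq:hinge} we have $d(\Exp_y(\pm b),p)\le|\pm b-\Log_yp|$, and therefore
\[
\Delta_y(b,\hat w)+\Delta_y(-b,\hat w)\ge|\hat w|^2-|\Log_yp|^2=2\Delta_y(0,\hat w).
\]
So $\Delta_y(0,\hat w)\le72L^6$. The zero vector is minimal, so Lemma~\ref{lemma:defect}(a) gives $\Delta_y(0,2w)\le144/L\le1/2$. In other words, $d(y,\Exp_y(2w))^2\ge4|w|^2-1$ on $\mathcal E$.

We apply this to the image of the Gaussian jump $(y,w)$ under the geodesic flow at time $-1$, which has the same law. With probability at least $1-C/L$ we obtain
\[
d(\Exp_y(-w),\Exp_yw)^2\ge4|w|^2-1 .
\]
Let $w^*=\Log_y(\Exp_yw)$. By~\eqref{eq:hinge}, the left-hand side is at most $|w^*+w|^2$. Since $|w^*|\le|w|$, it follows that
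\[
|w^*-w|^2=2|w^*|^2+2|w|^2-|w^*+w|^2\le1,
\]
which is (R2). This completes the proof of the proposition. \qed

\subsection{Proof of Lemma~\ref{lemma:partition}}

Write $h(r)=\frac12(n-r^2)$. For vectors $a,b$ in an $n$-dimensional Euclidean space and $v=a+b$, completing the square gives
\begin{equation}\label{eq:square}
(2\pi\sigma)^{-n/2}\exp\left\{\frac L2\left(n-\frac{|a|^2}{\tau}-\frac{|b|^2}{1-\tau}\right)\right\}=e^{Lh(|v|)}g_\sigma(a-\tau v),
\end{equation}
where $a-\tau v=(1-\tau)v-b$.

\smallskip
(a) Let $y'$ be the midpoint of a shortest geodesic from $y_-$ to $y_+$, so that $y_\pm=\Exp_{y'}(\pm\zeta)$ with $|\zeta|\le1$. For every $z\in M$, \eqref{eq:hinge} gives $d(z,y_\pm)\le|\Log_{y'}z\mp\zeta|$, whence
\[
\tfrac12\bigl(d(z,y_+)^2+d(z,y_-)^2\bigr)\le d(z,y')^2+1 .
\]
Thus $\sqrt{F(x,a,y_+)F(x,a,y_-)}\ge e^{-L}F(x,a,y')$ for every $a$. Let $v=\Log_xy'$. Then $|v|\le\sqrt n$, and $d(\Exp_xa,y')\le|v-a|$ by~\eqref{eq:hinge}. Hence~\eqref{eq:square} gives $F(x,a,y')\ge g_\sigma(a-\tau v)$. Integrating over $a$ proves (a).

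\smallskip
For the other two parts, fix $y\in M$ and $\ell\in\RR$, and let $X_\ell=\{x\in M:h(d(x,y))\le\ell\}$. For every $t\in\RR$, the set $\{v\in\RR^n:h(|v|)\ge t\}$ has volume
\begin{equation}\label{eq:level}
\omega_n(n-2t)_+^{n/2}\le\omega_nn^{n/2}e^{-t}=\theta Ve^{-t}.
\end{equation}
By~\eqref{eq:bishop}, it follows that
\begin{equation}\label{eq:Xl}
\vol(M\setminus X_\ell)\le\theta Ve^{-\ell}.
\end{equation}
Define a radial function on Euclidean $n$-space by
\[
K_\ell(b)=\int_{\{h(|v|)\le\ell\}}e^{Lh(|v|)}\,g_\sigma\bigl(b-(1-\tau)v\bigr)\dd v .
\]
We claim that for every Borel set $B\subseteq M$,
\begin{equation}\label{eq:campbell}
\int_{X_\ell}U_B(x,y)\dd x\le\int_BK_\ell(\Log_yz)\dd z .
\end{equation}
To see this, let $(z,a')$ be the image of $(x,a)$ under the geodesic flow at time one. This change of variables preserves the measure on $TM$, and $z=\Exp_xa$, $x=\Exp_z(-a')$, $|a'|=|a|$. Put $b=\Log_zy$ and $v=a'+b$. By~\eqref{eq:hinge} we have $d(x,y)\le|v|$, so $x\in X_\ell$ implies $h(|v|)\le\ell$. By~\eqref{eq:square}, $F(x,a,y)=e^{Lh(|v|)}g_\sigma(b-(1-\tau)v)$. Integrating first over $v\in T_zM$ and then over $z\in B$, and using $|b|=|\Log_yz|$, we obtain~\eqref{eq:campbell}.

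\smallskip
(b) By~\eqref{eq:campbell}, \eqref{eq:bishop} and~\eqref{eq:level},
\[
\int_{X_\ell}U(x,y)\dd x\le\int_{\{h(|v|)\le\ell\}}e^{Lh(|v|)}\dd v\le\int_{-\infty}^{\ell}Le^{Lt}\,\theta Ve^{-t}\dd t\le2\theta Ve^{(L-1)\ell}.
\]
Markov's inequality gives $\vol\{x\in X_\ell:U(x,y)>e^{L\ell}\}\le2\theta Ve^{-\ell}$. Adding~\eqref{eq:Xl} and taking $\ell=\log\lambda$ proves (b).

\smallskip
(c) Take $\ell=L$. By Stirling's formula,
\[
e^{h(|v|)}=(2\pi e)^{n/2}g_1(v)\le C\sqrt n\,\omega_nn^{n/2}g_1(v)=C\sqrt n\,\theta Vg_1(v).
\]
On the set $\{h(|v|)\le L\}$ we have $e^{Lh(|v|)}\le e^{L^2}e^{h(|v|)}$. Since $s_0=(1-\tau)^2+\sigma$, convolving the two Gaussian densities gives $K_L\le C\sqrt n\,e^{L^2}\theta Vg_{s_0}$. By~\eqref{eq:campbell}, the assumption on $B$ and Markov's inequality,
\[
\vol\{x\in X_L:U_B(x,y)>e^{-L^3/2}\}\le C\sqrt n\,e^{L^2-L^3/2}\,\theta V\le\theta V/n .
\]
Finally, $\vol(M\setminus X_L)\le\theta V/n$ by~\eqref{eq:Xl}. \qed

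\subsection{Proof of Proposition~\ref{prop:coupling}}

Put $\rho=(32L)^{-1/2}$. For a finite Borel measure $\nu$ on $\Sigma$ and a random vector $G$ with law $\gamma_{m_1}$, let
\[
Q(\nu)=\E\min\left\{e^{-m_1/2}\Bigl(\int e^{L\langle u,G\rangle}\nu(\mathrm du)\Bigr)^{1/L},\ e^{m_1/2}\right\}.
\]
The following lemma shows that $\nu$ is concentrated near a subspace of dimension not much larger than $Q(\nu)$.

\begin{lemma}\label{lemma:cluster}
There is an absolute constant $C_0$ with the following property. If $C_0LQ(\nu)<n$, then there is an orthogonal projection $\Pi$ of rank at most $C_0LQ(\nu)$ such that
\begin{equation}\label{eq:cluster}
\nu\{u:|u-\Pi u|>4\rho\}<e^{-12L}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha=n^{-1}e^{-12L}$ and write $D(u)$ for the open ball of radius $\rho$ about $u$. Call $u\in\Sigma$ heavy if $\nu(D(u))>\alpha$. Choose a maximal family $u_1,\ldots,u_l$ of heavy points at mutual distances at least $4\rho$, and let $R$ be the set of points of $\Sigma$ at distance greater than $4\rho$ from all of them. No point of $R$ is heavy. Put $k=l+\nu(R)/\alpha$. It suffices to prove that
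\begin{equation}\label{eq:k}
k':=\min\{k,n\}\le C_0LQ(\nu).
\end{equation}
Indeed, the hypothesis then forces $k=k'<n$. The projection onto the span of $u_1,\ldots,u_l$ has rank at most $k$, and it satisfies~\eqref{eq:cluster} because $\nu(R)\le k\alpha<e^{-12L}$.

We may assume that $k>0$. Rescale the restriction of $\nu$ to each $D(u_i)$ to have mass $\alpha$, add these measures to the restriction of $\nu$ to $R$, and multiply the sum by $k'/k$. This gives a measure $\nu'\le\nu$ of total mass $k'\alpha$. The sets $D(u_1),\ldots,D(u_l),R$ are at mutual distances at least $2\rho$, so
\begin{equation}\label{eq:spread}
\nu'(D(u))\le\alpha\qquad\text{for $\nu'$-almost every }u .
\end{equation}

Consider the random set $A=\{u:\langle u,G\rangle\ge m_1\}$ and let $Y=\nu'(A)$. Since $\tau m_1\le1$, the lower bound in~\eqref{eq:tail} gives
\[
\PP(u\in A)\ge cL^{-1}e^{-m_1/2}\qquad\text{for }u\in\Sigma .
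\]
If $u,u'\in\Sigma$ and $|u-u'|\ge\rho$, then $|u+u'|^2\le4(1+\tau-\rho^2/4)$. As $m_1\rho^2/8=2L$, the upper bound in~\eqref{eq:tail} gives
\[
\PP(u\in A,\,u'\in A)\le\PP(\langle u+u',G\rangle\ge2m_1)\le e^{-\frac{m_1}2(1-\tau+\rho^2/4)}\le Cn^{-2}e^{-m_1/2}.
\]
Let $u$ satisfy~\eqref{eq:spread}. If $Y>2\alpha$, then $\nu'(A\setminus D(u))>\alpha$. Hence
\[
\PP(u\in A,\,Y>2\alpha)\le\frac1\alpha\int_{\Sigma\setminus D(u)}\PP(u\in A,\,u'\in A)\,\nu'(\mathrm du')\le Cn^{-1}e^{-m_1/2},
\]
and so $\PP(u\in A,\,Y\le2\alpha)\ge cL^{-1}e^{-m_1/2}$. Integrating with respect to $\nu'$ yields
\begin{equation}\label{eq:EY}
\E\bigl[Y\ind_{\{Y\le2\alpha\}}\bigr]\ge ck'\alpha L^{-1}e^{-m_1/2}.
\end{equation}
We have $\int e^{L\langle u,G\rangle}\nu(\mathrm du)\ge e^{Lm_1}Y$. Thus, on the event $\{Y\le2\alpha\}$, the minimum in the definition of $Q(\nu)$ is at least $e^{m_1/2}Y^{1/L}$. On the same event $Y^{1/L}\ge(2\alpha)^{1/L-1}Y\ge cY/\alpha$, because $\alpha^{1/L}\ge e^{-13}$. Now~\eqref{eq:EY} gives $Q(\nu)\ge ck'/L$, which is~\eqref{eq:k}.
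\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
Let $J=8L^2$, so that $J/L=m_0$. For $0\le j\le J$ and $\xi\in\RR^n$, consider the measure
\[
\nu_{j,\xi}(\mathrm du)=e^{L\langle u,\xi\rangle-j/2}\mu(\mathrm du),
\]
whose total mass is $Z_{j/L}(\xi)$. Call $\xi$ \emph{$j$-admissible} if~\eqref{eq:cluster} holds for $\nu=\nu_{j,\xi}$ and some orthogonal projection $\Pi$ of rank at most $nL^{-2}$. For fixed $\Pi$ this is an open condition on $\xi$, so countably many projections suffice. We may therefore choose such a projection $\Pi_j(\xi)$ as a Borel function of $\xi$, setting $\Pi_j(\xi)=0$ if $\xi$ is not $j$-admissible.

Let $G_0,\ldots,G_{J-1}$ be independent with law $\gamma_{1/L}$. Starting from $\xi_0^\pm=0$, define recursively
\[
\bar\xi_j=\frac{\xi_j^++\xi_j^-}{2},\qquad P_j=\Pi_j(\bar\xi_j),\qquad\xi_{j+1}^+=\xi_j^++G_j,\qquad\xi_{j+1}^-=\xi_j^-+(I-2P_j)G_j .
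\]
The map $I-2P_j$ is orthogonal and is determined by $G_0,\ldots,G_{j-1}$. Hence both sequences have independent increments with law $\gamma_{1/L}$, and each of $\xi_j^\pm$ has law $\gamma_{j/L}$. We take $\xi^\pm=\xi_J^\pm$.

Since $\xi^+-\xi^-=2\sum_jP_jG_j$ is a sum of martingale differences,
\[
\E|\xi^+-\xi^-|^2\le4J\cdot nL^{-2}\cdot L^{-1}=32n/L .
\]
So the first inequality in~\eqref{eq:couplingconcl} fails with probability at most $32/L$.

Next we show that the walk is likely to remain admissible. Let $G$ have law $\gamma_{m_1}$ and be independent of the walk. Directly from the definitions,
\[
Q(\nu_{j,\xi})=\E\min\bigl\{Z_{m_1+j/L}(\xi+G)^{1/L},\,e^{m_1/2}\bigr\}.
\]
Each $Z_m$ is convex, so its value at $\bar\xi_j+G$ is at most the larger of its values at $\xi_j^\pm+G$. Therefore $\E Q(\nu_{j,\bar\xi_j})\le2N_{m_1+j/L}$. By Lemma~\ref{lemma:cluster}, if $\xi$ is not $j$-admissible, then $Q(\nu_{j,\xi})>n/(C_0L^3)$. Let $\Omega_j$ be the event that $\bar\xi_i$ is $i$-admissible for all $i<j$. By Markov's inequality and~\eqref{eq:couplinghyp},
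\[
\PP(\Omega_J^c)\le\frac{2C_0L^3}{n}\sum_{j=0}^{J-1}N_{m_1+j/L}\le\frac{2C_0}{L}.
\]

Finally, put $S_j=Z_{j/L}(\bar\xi_j)$. As $\bar\xi_{j+1}=\bar\xi_j+(I-P_j)G_j$, we have
\[
\E[S_{j+1}\mid G_0,\ldots,G_{j-1}]=\int\exp\Bigl\{\frac L2|u-P_ju|^2-\frac12\Bigr\}\,\nu_{j,\bar\xi_j}(\mathrm du).
\]
The integrand is at most $e^{-1/4}$ where $|u-P_ju|\le4\rho$, and at most $e^L$ on all of $\Sigma$. The event $\Omega_{j+1}$ is determined by $G_0,\ldots,G_{j-1}$, so~\eqref{eq:cluster} gives
\[
\E[S_{j+1}\ind_{\Omega_{j+1}}]\le e^{-1/4}\,\E[S_j\ind_{\Omega_j}]+e^{-11L}.
\]
Since $S_0=\mu(\Sigma)\le e^{L^2}$, iteration yields
\[
\E[S_J\ind_{\Omega_J}]\le e^{L^2-J/4}+5e^{-11L}\le6e^{-11L}.
\]
Hence the second inequality in~\eqref{eq:couplingconcl} fails with probability at most $2C_0/L+6e^{-L}$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:order}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
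Rescale the metric so that $\diam M=\sqrt n$. It suffices to derive a contradiction, for large $n$, from the assumption
\[
\theta:=\theta(M)\le nL^{-19}.
\]
Every closed ball of radius $\sqrt n$ equals $M$, so the hypothesis of Proposition~\ref{prop:flat} holds.

\smallskip
\emph{Step 1: comparison with a Euclidean partition function.}
For $x,y\in M$, push the measure $F(x,a,y)\dd a$ forward under $a\mapsto u_y(\Exp_xa)$, and let $\mu_{x,y}$ be the restriction of the result to $\Sigma\subset T_yM$. Then $\mu_{x,y}(\Sigma)\le U(x,y)$. Let $Z_m^{x,y}$ and $N_m^{x,y}$ be given by~\eqref{eq:Z} with $\mu=\mu_{x,y}$. For $z=\Exp_xa$ and $w\in T_yM$, the definition of the defect and~\eqref{eq:F} give
\begin{equation}\label{eq:shift}
F(x,a,\Exp_yw)=F(x,a,y)\exp\left\{L\langle u_y(z),\sqrt n\,w\rangle+\frac{L}{1-\tau}\Bigl(\Delta_y(\Log_yz,w)-\frac{|w|^2}{2}\Bigr)\right\}.
\end{equation}
Let $m_1\le m\le m_1+m_0$, so that $(m+1)/(1-\tau)\le m+2$. The defect in~\eqref{eq:shift} is nonnegative. Integrating over $a$, we therefore obtain
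\begin{equation}\label{eq:ZU}
Z_m^{x,y}(\sqrt n\,w)^{1/L}\le e\,U(x,\Exp_yw)^{1/L}\qquad\text{whenever }|w|^2\le m+1 .
\end{equation}

Let $(y,w)$ be a Gaussian jump of variance $m/n$, and let $x$ be uniformly distributed and independent of it. By Lemma~\ref{lemma:partition}(b), the right-hand side of~\eqref{eq:ZU} exceeds $\lambda$ with probability at most $3e\theta/\lambda$. By~\eqref{eq:chi}, $\PP(|w|^2>m+1)\le2e^{-n/(8m^2)}\le e^{-m_1/2}$. Consequently,
\begin{equation}\label{eq:EN}
\E N_m^{x,y}\le2+\int_1^{e^{m_1/2}}\frac{3e\theta}{\lambda}\dd\lambda\le C\theta L^2 .
\end{equation}

\smallskip
\emph{Step 2: choice of $x$ and $y$.}
Let $x$ and $y$ be independent and uniformly distributed. By Lemma~\ref{lemma:partition}(b), \eqref{eq:EN} and Markov's inequality, the measure $\mu_{x,y}$ violates~\eqref{eq:couplinghyp} with probability at most
\[
3\theta e^{-L}+C\theta L^8/n\le C/L .
\]
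Let $\mathcal W_{x,y}$ be the set of $w\in T_yM$ such that $(y,w)$ is regular and
\begin{equation}\label{eq:W}
U(x,\Exp_yw)\le e^{L^2},\qquad U_{B(y,w)}(x,\Exp_yw)\le e^{-L^3/2}.
\end{equation}
For each fixed regular $(y,w)$, condition (R3) and Lemma~\ref{lemma:partition}(b),(c) show that~\eqref{eq:W} fails for a set of $x$ of volume at most $5\theta V/n$. Together with Proposition~\ref{prop:flat}, this gives $\E\gamma_{m_0/n}(\mathcal W_{x,y})\ge1-C/L$. We can therefore fix $x,y\in M$ such that $\mu_{x,y}$ satisfies~\eqref{eq:couplinghyp} and $\gamma_{m_0/n}(\mathcal W_{x,y})\ge3/4$.

Apply Proposition~\ref{prop:coupling} to $\mu_{x,y}$ and put $w_\pm=\xi^\pm/\sqrt n$. Each of $w_\pm$ has law $\gamma_{m_0/n}$. Hence, with probability at least $1/2-C/L>0$, both vectors lie in $\mathcal W_{x,y}$ and~\eqref{eq:couplingconcl} holds. Fix such an outcome.

\smallskip
\emph{Step 3: the contradiction.}
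Write $y_\pm=\Exp_yw_\pm$, $B_\pm=B(y,w_\pm)$ and $F_\pm(a)=F(x,a,y_\pm)$. By~\eqref{eq:hinge}, (R2) and~\eqref{eq:couplingconcl},
\[
d(y_+,y_-)\le|\Log_yy_+-w_-|\le1+|w_+-w_-|\le2 .
\]
So Lemma~\ref{lemma:partition}(a) gives
\begin{equation}\label{eq:lower}
\int_{T_xM}\sqrt{F_+F_-}\dd a\ge e^{-L}.
\end{equation}

We now bound this integral from above. By the Cauchy--Schwarz inequality and~\eqref{eq:W}, the vectors $a$ with $\Exp_xa\in B_+$ contribute at most
\[
\sqrt{U_{B_+}(x,y_+)\,U(x,y_-)}\le e^{L^2/2-L^3/4},
\]
and the same bound holds for $B_-$. If $z=\Exp_xa$ lies in neither set, then $u_y(z)\in\Sigma$ and $\Delta_y(\Log_yz,w_\pm)\le1$. Moreover, $|w_\pm|^2\ge m_0-1$ by (R1). Thus~\eqref{eq:shift} gives
\[
F_\pm(a)\le F(x,a,y)\exp\bigl\{L\langle u_y(z),\xi^\pm\rangle-Lm_0/2+2L\bigr\}.
\]
By~\eqref{eq:couplingconcl}, these vectors $a$ contribute at most
\[
e^{2L}Z_{m_0}^{x,y}\Bigl(\frac{\xi^++\xi^-}2\Bigr)\le e^{-8L}.
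\]
The integral in~\eqref{eq:lower} is therefore at most $e^{-8L}+2e^{L^2/2-L^3/4}<e^{-L}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
The lower bound on $\Theta_n$ is Theorem~\ref{thm:main}, and the upper bound is given by the tori of Section~\ref{sec:tori}. If $\vol M=\omega_n$, then $\diam M=\theta(M)^{1/n}$. Since $\theta(M)$ is invariant under scaling, the infimum of these diameters is $\Theta_n^{1/n}$. It remains to note that $\log\Theta_n=\log n+O(\log\log n)$.
\end{proof}

\appendix

\section{Comparison geometry and Gaussian estimates}\label{app}

Let $M$ be closed and connected, with nonnegative sectional curvature. We use three classical theorems.

\emph{Toponogov's theorem}, in its hinge form~\cite[Thm.~2.2]{CE75}, states that for $a,b\in T_pM$,
\begin{equation}\label{eq:hinge}
d(\Exp_pa,\Exp_pb)\le|a-b|\qquad\text{if at least one of $a$ and $b$ is minimal.}
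\end{equation}
There is no restriction on the other vector.

\emph{Bishop's inequality}~\cite[Ch.~III]{Cha06} states that the Jacobian of $\Exp_p$ is at most one at minimal vectors. Hence
\begin{equation}\label{eq:bishop}
\int_M\varphi(\Log_pz)\dd z\le\int_{T_pM}\varphi(v)\dd v\qquad\text{for every Borel function }\varphi\ge0 .
\end{equation}
Let $\psi_p(r)$ be the volume of the ball of radius $r$ about $p$, divided by $\omega_nr^n$. The Bishop--Gromov inequality (same reference) states that $\psi_p$ is nonincreasing and at most one.

\emph{Liouville's theorem}~\cite[Ch.~VII]{Cha06} states that the geodesic flow preserves the measure $\mathrm dp\dd v$ on $TM$. The flow also preserves $|v|$, so it preserves the law of a Gaussian jump.

The next two lemmas are elementary consequences of these facts.

\begin{lemma}\label{lemma:defect}
Let $b,w\in T_yM$ with $b$ minimal, and put $z=\Exp_yb$ and $\eta(t)=\Exp_y(tw)$.
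\begin{enumerate}[(a)]
\item The function $\phi(t)=\Delta_y(b,tw)$ is nonnegative and convex on $\RR$, and $\phi(0)=0$. In particular, $\Delta_y(b,tw)\le t\Delta_y(b,w)$ for $t\in[0,1]$.
\item For every $\kappa>0$,
\[
\Delta_y(b,-\kappa w)+\kappa\Delta_y(b,w)\le\Delta_{\eta(1)}\bigl(\Log_{\eta(1)}z,\,-(1+\kappa)\dot\eta(1)\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\phi\ge0$ by~\eqref{eq:hinge}, and $\phi(0)=0$ because $b$ is minimal. For $r\in\RR$ let
\[
\phi_r(t)=\Delta_{\eta(r)}\bigl(\Log_{\eta(r)}z,\,(t-r)\dot\eta(r)\bigr).
\]
For the same reasons, $\phi_r\ge0$ and $\phi_r(r)=0$. Both $\phi$ and $\phi_r$ differ from $\frac12t^2|w|^2-\frac12d(z,\eta(t))^2$ by an affine function of $t$. Thus $\phi-\phi_r$ is an affine minorant of $\phi$ which agrees with $\phi$ at $r$. As $r$ is arbitrary, $\phi$ is convex, which proves (a).

The affine function $f=\phi_1-\phi$ satisfies $f(0)\ge0$ and $f(1)=-\phi(1)$. Hence
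\[
\phi_1(-\kappa)-\phi(-\kappa)=f(-\kappa)=(1+\kappa)f(0)-\kappa f(1)\ge\kappa\phi(1),
\]
which is (b).
\end{proof}

We write $\chi_k^2$ for a chi-squared random variable with $k$ degrees of freedom.

\begin{lemma}\label{lemma:mass}
For $p\in M$ and $s>0$ we have
\[
\int_Mg_s(d(p,z))\dd z=\E\,\psi_p\Bigl(\sqrt{s\chi_{n+2}^2}\Bigr).
\]
In particular, this integral is at most one and is nonincreasing in $s$.
\end{lemma}

\begin{proof}
Since $g_s(t)=\int_t^\infty s^{-1}rg_s(r)\dd r$, Fubini's theorem shows that the integral equals
\[
\int_0^\infty\psi_p(r)\,\omega_ns^{-1}r^{n+1}g_s(r)\dd r .
\]
The factor multiplying $\psi_p(r)$ is the density of $(s\chi_{n+2}^2)^{1/2}$.
\end{proof}

Finally, we recall three Gaussian estimates. For a standard normal variable $X$,
\begin{equation}\label{eq:tail}
ct^{-1}e^{-t^2/2}\le\PP(X\ge t)\le e^{-t^2/2}\qquad\text{for }t\ge1 .
\end{equation}
Chernoff's bound for the chi-squared distribution gives
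\begin{equation}\label{eq:chi}
\PP\bigl(|\chi_k^2/k-1|>\varepsilon\bigr)\le2e^{-k\varepsilon^2/8}\qquad\text{for }0<\varepsilon<1 .
\end{equation}
For every Borel set $A\subseteq\RR^n$ we have $\gamma_s(A)\int e^{\dist(v,A)^2/4s}\gamma_s(\mathrm dv)\le1$, see~\cite{Mau91}. Hence
\begin{equation}\label{eq:conc}
\gamma_s(A)\,\gamma_s\{v:\dist(v,A)>r\}\le e^{-r^2/4s}\qquad\text{for }r>0 .
\end{equation}

\end{document}
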